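\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}

\begin{document}

\title[Brownian representations]{The commutant and the type of the Brownian
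representations of path and loop groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Finite energy paths in a compact connected Lie group $G$ act on $L^2$ of Wiener
measure by left and by right translations. We prove that the two von Neumann
algebras so obtained are commutants of each other, and that inversion of paths
gives the modular conjugation of the constant function. For every semisimple $G$
both algebras are the injective factor of type $\mathrm{III}_1$. The same
commutation theorem and classification hold for based loops and pinned Wiener
measure. The energy representations of the interval and of the circle also
generate this factor. The proofs use an elementary $L^p$ estimate to take a
high frequency limit and a short time limit of Radon--Nikodym derivatives.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s.1}

\subsection{Basic setup}\label{s.1.1}

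Let $G\neq\{e\}$ be a compact connected Lie group, realized as a group of unitary
matrices, with normalized Haar measure $dx$. Fix $T>0$ and an $\Ad$--invariant
inner product $(\cdot,\cdot)$ on its Lie algebra $\g$. Let $W$ be the space of
continuous paths $g:[0,T]\to G$ with $g(0)=e$, let $\mu$ be Wiener measure on $W$,
and let $\cH=\cH_T:=L^2(W,\mu)$. The constant function $1$ is denoted by $\Omega$.
Inner products in complex Hilbert spaces are linear in the first variable.

The measure $\mu$ is invariant under $g\mapsto g^{-1}$. Each of
\[
b(t):=\int_0^t(\circ dg)\,g^{-1}\quad\text{and}\quad
\tilde b(t):=\int_0^tg^{-1}\circ dg=\int_0^t\Ad_{g^{-1}}db
\]
is a standard $\g$--valued Brownian motion which determines $g$, and inversion
replaces $b$ by $-\tilde b$.

\begin{nota}\label{n.1.1}
Let $\cP$ be the group of absolutely continuous $h:[0,T]\to G$ such that
$\alpha_h:=h'h^{-1}\in L^2([0,T],\g)$, with the $H^1$ topology. Its subgroups of
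based paths, loops and based loops are
\[
\cP_e:=\{h:h(0)=e\},\quad \cL:=\{h:h(0)=h(T)\},\quad \cL_e:=\cL\cap\cP_e .
\]
For a predictable $\g$--valued process $\theta$ such that
$\|\theta\|^2:=\int_0^T|\theta|^2dt$ is bounded, let
\[
Z(\theta):=\exp\Big(\int_0^T(\theta,db)-\frac12\|\theta\|^2\Big)
\quad\text{and}\quad\Phi(\theta):=Z(\theta)^{1/2}.
\]
\end{nota}

For non-random $\beta\in L^2([0,T],\g)$ the $\Phi(\beta)$ are the usual coherent
vectors. They are linearly independent, their span $\cC=\cC_T$ is dense in $\cH$,
and
\begin{equation}\label{e.1.1}
\langle\Phi(\alpha),\Phi(\beta)\rangle=e^{-\|\alpha-\beta\|^2/8}.
\end{equation}

The group $\cP$ acts on $W$ by $h\cdot g:=hg\,h(0)^{-1}$. This action replaces $db$
by $\alpha_h\,dt+\Ad_hdb$, so the law of $h\cdot g$ is $Z(\alpha_h)\mu$ by the
Cameron--Martin theorem.

\begin{df}\label{d.1.2}
For $F\in\cH$, $h\in\cP$ and $k\in\cP_e$, let
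\[
(U(h)F)(g):=\Phi(\alpha_h)(g)F(h^{-1}\cdot g),\quad
(JF)(g):=\overline{F(g^{-1})},\quad R(k):=JU(k)J .
\]
We call $U|_{\cP_e}$ and $R$ the left and right \textbf{Brownian representations},
and set
\[
\cM:=U(\cP_e)''\quad\text{and}\quad\cN:=R(\cP_e)''=J\cM J .
\]
For a constant path $x\in G$ we write $u(x):=U(x)$. If $\cA$ is a von Neumann
algebra on $\cH$, then $\cA^G:=\cA\cap u(G)'$.
\end{df}

The next lemma collects known facts; see \cite{AH,ADGV}.

\begin{lem}\label{l.1.3}
Let $h\in\cP$, $k\in\cP_e$, $x\in G$ and $\beta\in L^2([0,T],\g)$.
\begin{enumerate}
\item $U$ is a strongly continuous unitary representation, and
\begin{equation}\label{e.1.2}
U(h)\Phi(\beta)=\Phi(\alpha_h+\Ad_h\beta),\qquad J\Phi(\beta)=\Phi(-\Ad_g\beta).
\end{equation}
\item $u(x)R(k)u(x)^*=R(xkx^{-1})$, and
\begin{equation}\label{e.1.3}
(R(k^{-1})F)(g)=\Phi(\Ad_{gk^{-1}}\alpha_k)\,F(gk^{-1}).
\end{equation}
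\item $\cN\subset\cM'$, and $\Omega$ is cyclic and separating for $\cM$ and $\cN$.
\end{enumerate}
\end{lem}

\begin{proof}
The formulas follow from the transformation rules for $b$ and from
$\alpha_{k^{-1}}=-\Ad_{k^{-1}}\alpha_k$. Continuity follows from Eqs.~(\ref{e.1.1})
and (\ref{e.1.2}). Left and right translations are commuting nonsingular maps, so
the associated unitaries commute. Every $\beta$ equals $\alpha_k$ for a unique
$k\in\cP_e$. Hence $\Omega$ is cyclic for $\cM$, and therefore also for $J\cM J$.
\end{proof}

By Eq.~(\ref{e.1.2}), $U$ is the \textbf{energy representation} of the interval and
$U|_{\cL}$ is that of the circle. The coupling constant is absorbed in the inner
product on $\g$.

\subsection{The main theorems}\label{s.1.2}

Energy representations were introduced by Ismagilov \cite{Is}, Gelfand, Graev and
Vershik \cite{GGV}, and Albeverio and H{\o}egh-Krohn \cite{AH}. For irreducibility
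theorems in higher dimensions see these papers and \cite{AHT,Wa}. In dimension one
the representation is reducible \cite{AHT}, because of the right translations. (The
assertion of irreducibility in all dimensions in \cite{Sh} therefore cannot include
this case.) It behaves instead like a regular representation, and three questions
arise. Is $\cM'=\cN$? Is $\cM$ a factor? What is its type?

The closest earlier work is that of Albeverio, H{\o}egh-Krohn, Testard and Vershik
\cite{AHTV} from 1983; see also the book \cite{AHMTT}. For $G=SU(2)$ they obtained
factoriality, and type $\mathrm{III}$ when the time interval is the whole line.
Albeverio, Driver, Gordina and Vershik \cite{ADGV} returned to the subject. They
proved the cyclicity of $\Omega$ and the equivalence of the Brownian and energy
representations for general $G$, but did not settle the three questions. To our
knowledge these have remained open in this generality. The following theorems answer
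them on a bounded interval.

\begin{thm}[Commutation theorem]\label{t.1.4}
The modular conjugation of $(\cM,\Omega)$ is $J$, and the modular operator $\Delta$
satisfies $\Delta^{1/2}U(h)\Omega=R(h^{-1})\Omega$ for $h\in\cP_e$. In particular
\[
\cM'=\cN .
\]
Moreover, $\cQ:=U(\cL_e)'$ is generated by $\cN$ and the operators of multiplication
by $f(g(T))$, $f\in C(G)$.
\end{thm}

\begin{thm}[Factoriality]\label{t.1.5}
If $G$ is semisimple, then $U(\cL_e)$ and $\cN^G$ together generate $B(\cH)$.
Consequently $U(\cG)''$ is a factor for every group $\cG$ with
$\cL_e\subset\cG\subset\cP$.
\end{thm}

\begin{thm}[Type]\label{t.1.6}
Let $G$ be semisimple and let $\cG$ be one of $\cP$, $\cP_e$, $\cL$, $\cL_e$. Then
$U(\cG)''$ and $U(\cG)'$ are isomorphic to the injective factor of type
$\mathrm{III}_1$.
\end{thm}

These theorems are proved in Sections \ref{s.5}, \ref{s.3} and \ref{s.6},
respectively.

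One of our estimates resembles a result of Driver and Gordina \cite{DG}. They turn an
exponential moment bound for the logarithmic derivative of a heat kernel into an
$L^p$ bound for the Radon--Nikodym derivative of a translation. This ``integrated
Harnack inequality'' involves the size of the translation but not the dimension, so
it survives passage to a limit. They use it to prove quasi-invariance. For Wiener
measure the corresponding bound is elementary (Lemma \ref{l.2.1}). We use it along
families of translations of bounded energy which have no limit in the group, and
read off the structure of $\cM$ from the limiting operators.

\begin{rems}\label{r.1.7}
The three proofs run as follows.
\begin{enumerate}
\item A left and a right translation which oscillate at the same high frequency have
a product converging weakly to a multiplication operator. This gives Theorem
\ref{t.1.5}. Recovering multiplication operators from the generators is also the
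strategy of Kosyak \cite{Ko} for groups of infinite triangular matrices.
\item Let $S$ be the Tomita operator of $(\cM,\Omega)$. Then $JS$ is symmetric, and
Theorem \ref{t.1.4} amounts to saying that its polar part is $1$. The polar part
factors exactly when time is cut in two. A piece of length $\varepsilon$ changes its
coherent matrix elements by only $o(\varepsilon)$.
\item On an interval of length $\varepsilon$ the state defined by $\Omega$ fails to be
a trace at order $\sqrt\varepsilon$. Over $T/\varepsilon$ intervals these defects add
up to a Gaussian spectral distribution for $\log\Delta$ along a central sequence. This
forces type $\mathrm{III}_1$, however small $T$ is.
\end{enumerate}
\end{rems}

\subsection{Examples and applications}\label{s.1.3}

\begin{ex}\label{ex.1.8}
If $G$ is a torus, then $U(h)=R(h^{-1})$ is a Cameron--Martin translation of $b$.
Thus $\Delta=1$, and Theorem \ref{t.1.4} is the familiar statement that these
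translations generate a maximal abelian algebra. So semisimplicity cannot be dropped
from Theorems \ref{t.1.5} and \ref{t.1.6}.
\end{ex}

Let $\mu^x$ be Wiener measure pinned at $g(T)=x$. By Malliavin and Malliavin
\cite{MM}, $\mu^e$ is quasi-invariant under left and right translations by $\cL_e$.
Let $U_e$ and $R_e$ be the resulting unitary representations on $L^2(\mu^e)$.

\begin{cor}\label{c.1.9}
We have $U_e(\cL_e)'=R_e(\cL_e)''$. If $G$ is semisimple, this algebra and its
commutant are injective factors of type $\mathrm{III}_1$, and the representation
$(h,k)\mapsto U_e(h)R_e(k)$ of $\cL_e\times\cL_e$ is irreducible.
\end{cor}

The proof is in Section \ref{s.7}.

\begin{rem}\label{r.1.10}
Up to unitary equivalence the pair $(U_e,R_e)$ depends only on the measure class of
$\mu^e$. For simply connected $G$, the $H^1$ heat kernel measure on the based loop
group is equivalent to the pinned Wiener measure of the same variance \cite{DS,AD}.
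Corollary \ref{c.1.9} then also describes the regular representations defined by heat
kernel measure.
\end{rem}

\section{$L^p$ estimates and oscillating translations}\label{s.2}

\begin{lem}\label{l.2.1}
If $\|\theta\|\le C$ almost surely, then $\E Z(\theta)=1$ and
\begin{equation}\label{e.2.1}
\|Z(\theta)\|_{L^p(\mu)}\le\exp\Big(\frac{p-1}{2}C^2\Big)\quad\text{for }1\le p<\infty .
\end{equation}
\end{lem}

\begin{proof}
Novikov's criterion gives $\E Z(p\theta)=1$, and
$Z(\theta)^p=Z(p\theta)e^{(p^2-p)\|\theta\|^2/2}$.
\end{proof}

For $\theta=\alpha_h$ and $\theta=\Ad_{gh^{-1}}\alpha_h$, Eq.~(\ref{e.2.1}) bounds the
Radon--Nikodym derivatives of left and right translation by $h$. It is the path space
analogue of \cite[Theorem 1.6]{DG}.

\begin{prop}\label{p.2.2}
Let $a\in C^1([0,T],\g)$ and $X\in\g$. Put $\lambda_n:=\pi n/T$ and
$s_n(t):=\sqrt2\,\lambda_n^{-1}\sin(\lambda_nt)$, and define
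$h_n:=\exp(s_na)$ and $k_n:=\exp(s_nX)$ in $\cL_e$. Then $U(h_n)^*R(k_n^{-1})$
converges in the weak operator topology to multiplication by
\[
\exp\Big(-\frac18\int_0^T|a(t)-\Ad_{g(t)}X|^2dt\Big).
\]
\end{prop}

\begin{proof}
Let $\alpha_n:=\alpha_{h_n}$, $\gamma_n:=\Ad_{gk_n^{-1}}\alpha_{k_n}$ and
$\theta_n:=(\alpha_n+\gamma_n)/2$. Uniformly in $t$ and $g$,
\[
\alpha_n=\sqrt2\cos(\lambda_nt)\,a+O(1/n)\quad\text{and}\quad
\gamma_n=\sqrt2\cos(\lambda_nt)\Ad_gX .
\]
By the Riemann--Lebesgue lemma, for each $g$ we have
$\|\alpha_n-\gamma_n\|^2\to\|a-\Ad_gX\|^2$, and $\theta_n\to0$ weakly in
$L^2([0,T],\g)$.

We first show that $Z(\theta_n)\to\Omega$ weakly in $\cH$. The sequence is bounded by
Lemma \ref{l.2.1}. For non-random $\beta$,
\[
\E[Z(\theta_n)Z(\beta)]-1
=\E\Big[Z(\theta_n+\beta)\big(e^{\int_0^T(\theta_n,\beta)dt}-1\big)\Big].
\]
The first factor on the right is bounded in $L^2$ and the second tends to zero
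boundedly. Since the $Z(\beta)$ are total, the weak convergence follows.

Now let $F_1,F_2$ be bounded and continuous on $W$. By Eq.~(\ref{e.1.3}) and the
identity $\Phi(\alpha_n)\Phi(\gamma_n)=Z(\theta_n)e^{-\|\alpha_n-\gamma_n\|^2/8}$,
\[
\langle R(k_n^{-1})F_1,U(h_n)F_2\rangle
=\E\Big[Z(\theta_n)\,e^{-\|\alpha_n-\gamma_n\|^2/8}
F_1(gk_n^{-1})\overline{F_2(h_n^{-1}g)}\Big].
\]
As $h_n$ and $k_n$ tend uniformly to $e$, the function multiplying $Z(\theta_n)$
converges boundedly, hence in $L^2$, to $e^{-\|a-\Ad_gX\|^2/8}F_1\overline{F_2}$.
This proves the proposition, because such $F_1,F_2$ are dense and the operators are
unitary.
\end{proof}

\section{Proof of Theorem \ref{t.1.5}}\label{s.3}

\begin{proof}
Let $\cB$ be the von Neumann algebra generated by $U(\cL_e)$ and $\cN^G$. For
$k\in\cP_e$ it contains
\[
\bar R(k):=\int_GR(xkx^{-1})\,dx\in\cN^G .
\]
Apply Proposition \ref{p.2.2} to $ra$ and $\Ad_xX$, where $r\in\mathbb R$, and
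integrate over $x$. With $I_a(g):=\int_0^T\Ad_{g(t)^{-1}}a(t)\,dt$, we find that $\cB$
contains multiplication by
\[
\int_G\exp\Big(\frac r4(I_a,\Ad_xX)\Big)dx .
\]
Differentiating twice at $r=0$ shows that $\int_G(I_a,\Ad_xX)^2dx\in\cB$.

Let $X$ be a unit vector in a simple ideal $\g_j$ of $\g$. By Schur's lemma the last
function equals $|\mathrm{pr}_{\g_j}I_a|^2/\dim\g_j$. Summing over the simple ideals
and polarizing gives $(I_a,I_{a'})\in\cB$ for all $a,a'$. Let $a$ concentrate at $t$
and $a'$ at $0$. By bounded convergence, all matrix entries of $\Ad_{g(t)}$ belong to
$\cB$. The map $\Ad$ is a covering of its image and $g(0)=e$, so these entries, for
rational $t$, separate the points of $W$. Hence they generate its Borel
$\sigma$--algebra. Therefore $L^\infty(\mu)\subset\cB$, and so
$\cB'\subset L^\infty(\mu)$.

Let $1_A$ be a projection in $\cB'$. For $k\in\cP_e$,
\[
0=\langle\bar R(k)1_A,1_{A^c}\rangle
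=\int_G\langle R(xkx^{-1})1_A,1_{A^c}\rangle\,dx .
\]
The integrand is continuous and non-negative, so it vanishes at $x=e$. Thus $A$ is
invariant, up to null sets, under right translations, and $F:=J1_A$ is invariant under
left translations. This gives $\E[FZ(\alpha_h)]=\E F$ for all $h\in\cP_e$. Hence
$F-\E F$ is orthogonal to a total set, and $F$ is constant. We have shown
$\cB'=\mathbb C1$.

Finally, if $\cL_e\subset\cG\subset\cP$, then $U(\cL_e)\subset U(\cG)''$ and
$\cN^G\subset U(\cG)'$. So the center of $U(\cG)''$ is contained in $\cB'$.
\end{proof}

\section{Properties of the Tomita operator}\label{s.4}

In this section and the next, $G$ need not be semisimple. The length of the time
interval will vary and is shown as a subscript. We refer to \cite{Ta} for modular
theory.

\subsection{A splitting formula}\label{s.4.1}

Let $S_\tau$ be the closure of $y\Omega\mapsto y^*\Omega$, $y\in\cM_\tau$. Write its
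polar decomposition as $S_\tau=\hat J_\tau\Delta_\tau^{1/2}$. Tomita's theorem states
that $\hat J_\tau\cM_\tau\hat J_\tau=\cM_\tau'$. Define
\[
D_\tau:=J_\tau S_\tau=V_\tau\Delta_\tau^{1/2},\quad\text{where }
V_\tau:=J_\tau\hat J_\tau .
\]
Then $D_\tau$ is closed, linear and injective with dense range. Its polar part is the
unitary $V_\tau$, and $V_\tau\Omega=\Omega$. Our aim is to prove $V_\tau=1$.

By Kaplansky's density theorem, $\cC_\tau$ is a core for $D_\tau$. For $h\in\cP_e$,
\begin{equation}\label{e.4.1}
D_\tau\Phi(\alpha_h)=R(h^{-1})\Omega=\Phi(\Ad_{gh^{-1}}\alpha_h).
\end{equation}
It follows that $D_\tau$ commutes with $u(G)$. It is also symmetric:
\[
\langle R(h^{-1})\Omega,U(k)\Omega\rangle
=\langle U(k^{-1})\Omega,R(h)\Omega\rangle
=\langle U(h)\Omega,R(k^{-1})\Omega\rangle .
\]
Here we first used $\cN\subset\cM'$ and then applied $J$ to both vectors.

Decompose $\cH_\tau=\bigoplus_\pi E_\pi\otimes\cH_\tau^\pi$ under $u(G)$. The sum is
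over the irreducible representations $(\pi,E_\pi)$ which occur; by Brownian scaling
this set does not depend on $\tau$. Then
\[
D_\tau=\bigoplus_\pi1\otimes D_\tau^\pi\quad\text{and}\quad
V_\tau=\bigoplus_\pi1\otimes V_\tau^\pi ,
\]
where $D_\tau^\pi$ is closed and symmetric with polar part $V_\tau^\pi$. Cutting the
increments of $b$ at time $\varepsilon$ gives
\[
\cH_{\varepsilon+\tau}=\cH_\varepsilon\otimes\cH_\tau
=\bigoplus_\pi(\cH_\varepsilon\otimes E_\pi)\otimes\cH_\tau^\pi .
\]
We view elements of $\cH_\varepsilon\otimes E_\pi$ as $E_\pi$--valued functions of a
path $g$ on $[0,\varepsilon]$. Define $D_{\varepsilon,\pi}$ on
$\cC_\varepsilon\otimes E_\pi$ by
\begin{equation}\label{e.4.2}
D_{\varepsilon,\pi}(\Phi(\alpha_h)\otimes v)
:=\Phi(\Ad_{gh^{-1}}\alpha_h)\,\pi\big(g(\varepsilon)h(\varepsilon)^{-1}\big)v ,
\end{equation}
where $h$ is a based path on $[0,\varepsilon]$.

\begin{prop}\label{p.4.1}
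The operator $D_{\varepsilon,\pi}$ is symmetric. Its closure, denoted by the same
symbol, has a unitary polar part $V_{\varepsilon,\pi}$. Moreover,
\begin{equation}\label{e.4.3}
D_{\varepsilon+\tau}=\bigoplus_\pi D_{\varepsilon,\pi}\,\bar\otimes\,D_\tau^\pi
\quad\text{and}\quad
V_{\varepsilon+\tau}=\bigoplus_\pi V_{\varepsilon,\pi}\otimes V_\tau^\pi ,
\end{equation}
where $\bar\otimes$ denotes the closure of the algebraic tensor product.
\end{prop}

\begin{proof}
For based paths on $[0,\varepsilon+\tau]$ write
$g(\varepsilon+s)=g_2(s)g(\varepsilon)$ and $h(\varepsilon+s)=h_2(s)h(\varepsilon)$.
Then $g_2$ is the path determined by the increments of $b$ after time $\varepsilon$,
and $\alpha_h(\varepsilon+\cdot)=\alpha_{h_2}$. With
$y:=g(\varepsilon)h(\varepsilon)^{-1}$ and $k:=yh_2y^{-1}$,
\[
(\Ad_{gh^{-1}}\alpha_h)(\varepsilon+\cdot)=\Ad_{g_2yh_2^{-1}}\alpha_{h_2}
=\Ad_{g_2k^{-1}}\alpha_k .
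\]
Since $R(k^{-1})\Omega=u(y)R(h_2^{-1})\Omega$ for each fixed $y$,
Eq.~(\ref{e.4.1}) gives
\begin{equation}\label{e.4.4}
D_{\varepsilon+\tau}(\Phi(\alpha_h)\otimes\xi)
=\Phi(\Ad_{gh^{-1}}\alpha_h)\,u\big(g(\varepsilon)h(\varepsilon)^{-1}\big)D_\tau\xi
\end{equation}
for every based $h$ on $[0,\varepsilon]$ and every $\xi\in\cC_\tau$.

The right side is the image of $D_\tau\xi$ under an isometry. Therefore
Eq.~(\ref{e.4.4}) extends to $\xi\in\Dom D_\tau$. For the same reason, the vectors
$\Phi(\alpha_h)\otimes\xi$, where $\xi\in\Dom D_\tau$ has finitely many isotypic
components, span a core for $D_{\varepsilon+\tau}$. On this core,
\[
D_{\varepsilon+\tau}(\xi_1\otimes\xi_2)=D_{\varepsilon,\pi}\xi_1\otimes D_\tau^\pi\xi_2
\quad\text{for }\xi_1\in\cC_\varepsilon\otimes E_\pi,\ \xi_2\in\Dom D_\tau^\pi .
\]
Choose $\xi_2$ so that the real number $\langle D_\tau^\pi\xi_2,\xi_2\rangle$ is not
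zero. The symmetry of $D_{\varepsilon+\tau}$ then implies that of
$D_{\varepsilon,\pi}$. Taking closures proves the first identity in
Eq.~(\ref{e.4.3}).

As $D_{\varepsilon+\tau}$ is injective with dense range, so is $D_{\varepsilon,\pi}$.
Hence $V_{\varepsilon,\pi}$ is unitary. The second identity follows because the polar
decomposition of a closed tensor product is the tensor product of the polar
decompositions; see \cite[Section 11.2]{KR}.
\end{proof}

For the trivial representation $D_{\varepsilon,\pi}=D_\varepsilon$. Taking absolute
values in that summand and using induction, we obtain
\begin{equation}\label{e.4.5}
\Delta_{n\varepsilon}^{it}\,\xi^{\otimes n}=(\Delta_\varepsilon^{it}\xi)^{\otimes n}
\quad\text{whenever }\xi\in\cH_\varepsilon\text{ is fixed by }u(G).
\end{equation}

\subsection{Short time estimates}\label{s.4.2}

\begin{nota}\label{n.4.2}
Let $0<\varepsilon\le T$, $\eta:=\sqrt\varepsilon$ and
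$B(s):=\eta^{-1}b(\varepsilon s)$ for $0\le s\le1$. This identifies every
$\cH_\varepsilon$ with the $L^2$ space of one Brownian motion $B$. Whenever we work in
$\cH_\varepsilon$, paths are parametrized by $s\in[0,1]$ and $\Phi$ is formed with $B$.
Thus $\alpha_h$ is replaced by $\hat\alpha_h:=\eta^{-1}h'h^{-1}$, and $g$ is replaced by
the solution of
\[
dg_\eta=\eta\,(\circ dB)\,g_\eta,\qquad g_\eta(0)=e .
\]
\end{nota}

Since $g_\eta$ is bounded, two applications of the Burkholder--Davis--Gundy inequality
give
\begin{equation}\label{e.4.6}
\sup_{s\le1}|g_\eta(s)-1-\eta B(s)|=O(\eta^2)\quad\text{in }L^p\text{ for all }p<\infty .
\end{equation}
The same holds in any fixed representation of $G$.

Next let $\beta\in L^2([0,1],\g)$ be non-random and let $y$ be a continuous adapted
$G$--valued process. Put $\ell:=\frac12\int_0^1(\Ad_y\beta-\beta,dB)$. Then
$\Phi(\Ad_y\beta)=e^\ell\Phi(\beta)$, so
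\begin{equation}\label{e.4.7}
\begin{split}
|\Phi(\Ad_y\beta)-\Phi(\beta)|&\le|\ell|\,\big(\Phi(\Ad_y\beta)+\Phi(\beta)\big),\\
|\Phi(\Ad_y\beta)-(1+\ell)\Phi(\beta)|&\le\ell^2\,\big(\Phi(\Ad_y\beta)+\Phi(\beta)\big).
\end{split}
\end{equation}
By Lemma \ref{l.2.1}, each $L^p$ norm of the last factor is bounded in terms of
$\|\beta\|$ alone. Also $\|\ell\|_{L^p}\le C_p\|\beta\|\,\|\sup_s|y(s)-1|\|_{L^p}$.

Let $c_\pi$ be the scalar by which $-\sum_id\pi(X_i)^2$ acts, where $\{X_i\}$ is an
orthonormal basis of $\g$.

\begin{lem}\label{l.4.3}
As $\varepsilon\downarrow0$ the following hold.
\begin{enumerate}
\item $D_{\varepsilon,\pi}\xi\to\xi$ for $\xi\in\cC_1\otimes E_\pi$, and
$V_{\varepsilon,\pi}^*\to1$ strongly.
\item For $X\in\g$ define an operator $A_{\varepsilon,\pi}$ on $E_\pi$ by
\[
\langle A_{\varepsilon,\pi}v,v'\rangle
:=\big\langle(1-V_{\varepsilon,\pi}^*)(\Phi(\eta X)\otimes v),\,
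\Phi(\eta X)\otimes v'\big\rangle .
\]
Then $\|A_{\varepsilon,\pi}\|=o(\varepsilon)$ for each $\pi$. Moreover
$\|A_{\varepsilon,\pi}\|\le C(1+c_\pi)\varepsilon$, with $C$ independent of $\pi$ and
of $\varepsilon\le T$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $h$ be the based path with $h'h^{-1}=\eta\beta$, and let $y:=g_\eta h^{-1}$. Then
Eq.~(\ref{e.4.2}) gives
\begin{equation}\label{e.4.8}
(D_{\varepsilon,\pi}-1)(\Phi(\beta)\otimes v)
=\big[\Phi(\Ad_y\beta)-\Phi(\beta)\big]\pi(y(1))v+\Phi(\beta)\big[\pi(y(1))-1\big]v .
\end{equation}
For fixed $\beta$ we have $\sup_s|y(s)-1|=O(\eta)$ in every $L^p$. So both terms tend to
zero in $L^2$, by Eq.~(\ref{e.4.7}) and H\"older's inequality. Eq.~(\ref{e.A.1}) of
Appendix \ref{s.A} now shows that $V_{\varepsilon,\pi}^*\to1$ on a dense set. This proves
item (1).

For item (2) take $\beta=\eta X$ and $\xi_v:=\Phi(\eta X)\otimes v$. Then
$h(s)=\exp(\eta^2sX)$, and the first term in Eq.~(\ref{e.4.8}) has norm at most
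$C\eta^2|v|$, uniformly in $\pi$. For the second term use
$\|\pi(x)-1\|\le\sqrt{c_\pi}\,d(e,x)$, where $d$ is the Riemannian distance. This gives
\[
\|(D_{\varepsilon,\pi}-1)\xi_v\|\le C\eta\sqrt{1+c_\pi}\,|v| .
\]
For fixed $\pi$, Eq.~(\ref{e.4.6}) and $\Phi(\eta X)=1+O(\eta)$ in $L^4$ give
\[
(D_{\varepsilon,\pi}-1)\xi_v=\eta\,d\pi(B(1))v+O(\eta^2)\quad\text{in }L^2 .
\]
The vector $d\pi(B(1))v$ does not depend on $\varepsilon$. Hence, by item (1),
\[
\|(1-V_{\varepsilon,\pi}^*)(D_{\varepsilon,\pi}-1)\xi_v\|=o(\eta).
\]
Both claims now follow from Eq.~(\ref{e.A.2}), since $\dim E_\pi<\infty$.
\end{proof}

\section{Proof of Theorem \ref{t.1.4}}\label{s.5}

\subsection{Paths}\label{s.5.1}

Fix a step function $\alpha:[0,T]\to\g$. For $0<\tau\le T$, let $\xi_\tau\in\cH_\tau$ be
the coherent vector of $t\mapsto\alpha(T-\tau+t)$, and let $\xi_\tau^\pi$ be its
isotypic components. By Eqs.~(\ref{e.1.1}) and (\ref{e.1.2}),
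\begin{equation}\label{e.5.1}
\sum_\pi c_\pi\|\xi_\tau^\pi\|^2
=\sum_i\lim_{r\to0}\frac{\|u(e^{rX_i})\xi_\tau-\xi_\tau\|^2}{r^2}
\le\frac14\sum_i\|[X_i,\alpha]\|^2 .
\end{equation}
Set $f(\tau):=\langle V_\tau^*\xi_\tau,\xi_\tau\rangle$.

Suppose that $\alpha$ has the constant value $X$ on $(T-\tau-\varepsilon,T-\tau)$. In
Notation \ref{n.4.2} we then have $\xi_{\varepsilon+\tau}=\Phi(\eta X)\otimes\xi_\tau$.
By Eq.~(\ref{e.4.3}),
\[
|f(\tau)-f(\tau+\varepsilon)|
=\Big|\sum_\pi\big\langle(A_{\varepsilon,\pi}\otimes(V_\tau^\pi)^*)\xi_\tau^\pi,
\xi_\tau^\pi\big\rangle\Big|
\le\sum_\pi\|A_{\varepsilon,\pi}\|\,\|\xi_\tau^\pi\|^2 .
\]
Lemma \ref{l.4.3} and Eq.~(\ref{e.5.1}) bound this by $C\varepsilon$, uniformly in
$\tau$. So $f$ is Lipschitz on $(0,T]$. For fixed $\tau<T$ the same sum is
$o(\varepsilon)$, by dominated convergence. Thus the right derivative of $f$ vanishes
everywhere, and $f$ is constant.

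As $\tau\downarrow0$ we have $\|\xi_\tau-\Omega\|\to0$, while $V_\tau\Omega=\Omega$.
Hence $f(T)=1$, which means that $V_T\Phi(\alpha)=\Phi(\alpha)$. These vectors are total
in $\cH$, so $V_T=1$. Therefore $J=\hat J_T$ and $D_T=\Delta^{1/2}$, and Tomita's theorem
gives $\cM'=J\cM J=\cN$.

\subsection{Loops}\label{s.5.2}

What remains is an instance of Landstad duality \cite{La}, which we check directly. The
group $\cL_e$ is normal in $\cP_e$, with quotient $G$. So $G$ acts on $\cQ=U(\cL_e)'$ by
\[
\gamma_x(y):=U(h)yU(h)^*,\quad\text{where }h\in\cP_e\text{ and }h(T)=x .
\]
The action is continuous because $h\mapsto h(T)$ has continuous local sections. Its
fixed point algebra is $\cM'=\cN$. Hence
\begin{equation}\label{e.5.2}
\Pi:=\int_G\gamma_x\,dx
\end{equation}
is a faithful normal conditional expectation of $\cQ$ onto $\cN$.

Let $\pi$ be any irreducible unitary representation of $G$, and let $m_{ij}\in\cQ$ be
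multiplication by $\pi_{ij}(g(T))$. Then $\gamma_x(m_{ij})$ is multiplication by
$\pi_{ij}(x^{-1}g(T))$. Therefore, for $y\in\cQ$,
\[
\sum_{i,j}m_{ij}\,\Pi(m_{ij}^*y)=\int_G\operatorname{tr}\pi(x)\,\gamma_x(y)\,dx .
\]
By the Peter--Weyl theorem, the algebra generated by $\cN$ and the functions of $g(T)$
contains $\int_G\kappa(x)\gamma_x(y)\,dx$ for every continuous class function $\kappa$.
Letting $\kappa$ run through an approximate identity shows that it contains $y$. This
completes the proof of Theorem \ref{t.1.4}.\qed

\section{A central sequence with Gaussian modular spectrum}\label{s.6}

In this section $G$ is semisimple, and Notation \ref{n.4.2} is in force on
$\cH_\varepsilon$. Fix a unit vector $X\in\g$ and let $\chi(s):=\min(s,1-s)$. Define
\[
a_\varepsilon:=\int_G\big[U(e^{\eta\chi\Ad_xX})+U(e^{-\eta\chi\Ad_xX})\big]dx
\quad\text{and}\quad v_\varepsilon:=e^{ia_\varepsilon}.
\]
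The operator $a_\varepsilon$ is self-adjoint and commutes with $u(G)$. For $n$ a power of
$2$ and $\varepsilon=T/n$, let
\[
w_n:=v_\varepsilon^{\otimes n}\quad\text{on }\cH=\cH_\varepsilon^{\otimes n}.
\]
By Eq.~(\ref{e.1.2}), $U(h)$ is the tensor product of the operators attached to the
restrictions of $h$ to the $n$ subintervals. Since $\chi(0)=\chi(1)=0$, it follows that
$w_n$ is a unitary in $U(\cL_e)''\cap u(G)'$.

\begin{lem}\label{l.6.1}
Let $k\in\cP_e$, and suppose that $\alpha_k$ is a step function whose jumps occur at
dyadic rational multiples of $T$. Then $[U(k),w_n]\to0$ strongly.
\end{lem}

\begin{proof}
For $Y\in\g$ let $\kappa_Y(s):=e^{sY}$, $0\le s\le1$, and
\[
\Psi_\varepsilon(Y):=\langle U(\kappa_Y)v_\varepsilon U(\kappa_Y)^*\Omega,
v_\varepsilon\Omega\rangle .
\]
The power $a_\varepsilon^j$ is the integral of $U(h)$ against a positive measure of mass
$2^j$. This measure is carried by products $h$ of $j$ loops of the form
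$e^{\pm\eta\chi\Ad_xX}$. For such $h$ we have $\|\hat\alpha_h\|\le j$ and
$\sup_sd(e,h(s))\le j\eta$, and
\[
\hat\alpha_{\kappa_Yh\kappa_Y^{-1}}
=\Ad_{\kappa_Y}\big(\hat\alpha_h+\eta^{-1}(1-\Ad_h)Y\big).
\]
For $|Y|\le1$, this element of $L^2([0,1],\g)$ and its first two derivatives in $Y$ have
norm at most $Cj$, uniformly in $\varepsilon$. Expand both copies of $v_\varepsilon$ in
power series and use Eq.~(\ref{e.1.1}). The second derivatives of $\Psi_\varepsilon$ on
the unit ball are then bounded by
\[
C\sum_{j,l\ge0}\frac{2^{j+l}}{j!\,l!}(1+j+l)^4<\infty .
\]
Moreover $\Psi_\varepsilon(0)=1$ and $\Psi_\varepsilon$ is $\Ad$--invariant. Its
differential at $0$ is an invariant linear functional on the semisimple algebra $\g$, so
it is zero. Hence $\Psi_\varepsilon(Y)=1+O(|Y|^2)$, uniformly in $\varepsilon$.

For large $n$, $\alpha_k$ has a constant value $Y_i$ on the $i$th subinterval. There $k$
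has the form $\kappa_{\varepsilon Y_i}x_i$ with $x_i\in G$. Since $v_\varepsilon$ commutes
with $u(x_i)$,
\[
\langle U(k)w_nU(k)^*\Omega,w_n\Omega\rangle
=\prod_{i=1}^n\Psi_\varepsilon(\varepsilon Y_i)=1+O(n\varepsilon^2)\longrightarrow1 .
\]
So the bounded sequence $U(k)w_nU(k)^*-w_n$ in $\cM$ tends to zero on $\Omega$. As
$\Omega$ is cyclic for $\cM'$, it tends to zero strongly.
\end{proof}

\begin{lem}\label{l.6.2}
As $\varepsilon\downarrow0$, the vectors
$\eta^{-1}(\Delta_\varepsilon^{1/2}-1)v_\varepsilon\Omega$ converge in norm to a non-zero
vector $\zeta$.
\end{lem}

\begin{proof}
Let $a_\varepsilon':=J_\varepsilon a_\varepsilon J_\varepsilon$, which commutes with
$a_\varepsilon$. By Theorem \ref{t.1.4},
$\Delta_\varepsilon^{1/2}v_\varepsilon\Omega=J_\varepsilon v_\varepsilon^*\Omega
=e^{ia_\varepsilon'}\Omega$. Therefore
\begin{equation}\label{e.6.1}
(\Delta_\varepsilon^{1/2}-1)v_\varepsilon\Omega
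=i\int_0^1e^{ira_\varepsilon'}e^{i(1-r)a_\varepsilon}
(a_\varepsilon'-a_\varepsilon)\Omega\,dr .
\end{equation}
By Eq.~(\ref{e.1.2}), $U(e^{\eta\chi Y})$ converges strongly to the unitary
$\Phi(\beta)\mapsto\Phi(\beta+\chi'Y)$. By Eqs.~(\ref{e.1.2}) and (\ref{e.4.7}),
$J_\varepsilon$ converges strongly to the conjugation $\Phi(\beta)\mapsto\Phi(-\beta)$.
Since both signs occur in its definition, $a_\varepsilon$ has the same strong limit $a_0$
as $a_\varepsilon'$. By Eq.~(\ref{e.6.1}) it suffices to show that
$\eta^{-1}(a_\varepsilon'-a_\varepsilon)\Omega$ has a non-zero limit $\zeta_0$; then
$\zeta=ie^{ia_0}\zeta_0$.

Put
\[
P:=\int_0^1\chi'\,dB\quad\text{and}\quad\Lambda:=\int_0^1\chi'\,[B,dB].
\]
For a unit vector $Y\in\g$, Eqs.~(\ref{e.4.1}), (\ref{e.4.6}) and (\ref{e.4.7}) give
\begin{align*}
\eta^{-1}(D_\varepsilon-1)U(e^{\eta\chi Y})\Omega
&=\eta^{-1}\big[\Phi(\chi'\Ad_{g_\eta}Y)-\Phi(\chi'Y)\big]\\
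&\longrightarrow-\tfrac12\,e^{(Y,P)/2-1/4}\,(Y,\Lambda)
\end{align*}
in $L^2$, uniformly in $Y$. Take $Y=\pm\Ad_xX$, add, and integrate over $x$. The limit
$\zeta_0$ exists, and
\[
\zeta_0=-e^{-1/4}\,(\Gamma(P),\Lambda),\quad\text{where }
\Gamma(P):=\int_G\sinh\big(\tfrac12(\Ad_xX,P)\big)\Ad_xX\,dx .
\]

Suppose that $\zeta_0=0$ almost surely. Let $p$ be a smooth $\g$--valued function
supported in $(0,1/2)$. The Cameron--Martin shift $B\mapsto B+rp$ leaves $P$ unchanged.
It turns $\Lambda$ into a quadratic polynomial in $r$ with leading coefficient
$\int[p,p']\,ds$. Using $r=0,\pm1$ we get $(\Gamma(P),\int[p,p']\,ds)=0$ almost surely.
Taking $p=p_1Y_1+p_2Y_2$ with scalar $p_1,p_2$ shows that these integrals span
$[\g,\g]=\g$. Hence $\Gamma(P)=0$ almost surely. This is impossible, since
$(\Gamma(P),P)>0$ whenever $(X,P)\ne0$.
\end{proof}

The next step is Le Cam's passage from differentiability in quadratic mean to asymptotic
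normality \cite{LC}, applied to spectral measures.

\begin{prop}\label{p.6.3}
For every $t\in\mathbb R$,
\begin{equation}\label{e.6.2}
\lim_{n\to\infty}\langle\Delta^{it}w_n\Omega,w_n\Omega\rangle
=\exp\big(-2T\|\zeta\|^2(t^2+it)\big).
\end{equation}
\end{prop}

\begin{proof}
Let $m_\varepsilon$ be the spectral measure of $\log\Delta_\varepsilon$ in the unit vector
$v_\varepsilon\Omega$. Then
$\int e^\lambda m_\varepsilon(d\lambda)=\|v_\varepsilon^*\Omega\|^2=1$. The measure
\[
\nu_\varepsilon(d\lambda):=\varepsilon^{-1}(e^{\lambda/2}-1)^2m_\varepsilon(d\lambda)
\]
is the spectral measure of the vector in Lemma \ref{l.6.2}. By Lemma \ref{l.4.3}(1),
$\Delta_\varepsilon^{1/2}\xi\to\xi$ on a dense set. So the spectral projection of
$\log\Delta_\varepsilon$ for the complement of any neighborhood of $0$ tends strongly to
zero. Together with Lemma \ref{l.6.2}, this shows that
$\nu_\varepsilon\to\|\zeta\|^2\delta_0$ against bounded continuous functions.

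The function
\[
q_t(\lambda):=\frac{e^{it\lambda}-1-it(e^\lambda-1)}{(e^{\lambda/2}-1)^2}
\]
is bounded and continuous, with $q_t(0)=-2(t^2+it)$. Hence
\[
\int e^{it\lambda}m_\varepsilon(d\lambda)=1+\varepsilon\int q_t\,d\nu_\varepsilon
=1-2\varepsilon\|\zeta\|^2(t^2+it)+o(\varepsilon).
\]
By Eq.~(\ref{e.4.5}), $\langle\Delta^{it}w_n\Omega,w_n\Omega\rangle$ is the $n$th power of
this number, and $n=T/\varepsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{t.1.6}}\label{s.6.1}

\begin{proof}
By Theorem \ref{t.1.4}, the commutants of $U(\cL_e)$, $U(\cL)$, $U(\cP_e)$ and $U(\cP)$
are
\begin{equation}\label{e.6.3}
\cQ,\qquad\cQ^G,\qquad\cN,\qquad\cN^G .
\end{equation}
They are factors by Theorem \ref{t.1.5}.

With $\Pi$ as in Eq.~(\ref{e.5.2}), let $\psi(y):=\langle\Pi(y)\Omega,\Omega\rangle$. This
is a faithful normal state on $\cQ$; let $\sigma$ be its modular group. By Takesaki's
theorem \cite[Theorem IX.4.2]{Ta}, the range of a $\psi$--preserving normal conditional
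expectation is $\sigma$--invariant, and on it $\sigma$ is the modular group of the
restricted state. Thus $\sigma_t(y)=\Delta^{-it}y\Delta^{it}$ for $y\in\cN=\cM'$.
Conjugation by $u(x)$ commutes with $\Pi$, so it preserves $\psi$ and commutes with
$\sigma$. Hence all four algebras in Eq.~(\ref{e.6.3}) are $\sigma$--invariant.

The unitaries $z_n:=Jw_nJ$ lie in $R(\cL_e)''\cap u(G)'$, and so in each of the four
algebras. They commute with the functions of $g(T)$. By Lemma \ref{l.6.1},
$[R(k),z_n]\to0$ strongly for $k$ in a dense subset of $\cP_e$, and then also
$[R(k)^*,z_n]\to0$ strongly. By Theorem \ref{t.1.4}, these operators $R(k)$ and the
functions of $g(T)$ generate a weakly dense $*$--subalgebra of $\cQ$. Every $y$ in this
subalgebra satisfies $[y,z_n]\to0$ strongly. Finally,
\[
\psi(z_n^*\sigma_t(z_n))=\langle\Delta^{-it}Jw_n\Omega,Jw_n\Omega\rangle
=\langle\Delta^{it}w_n\Omega,w_n\Omega\rangle .
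\]
By Proposition \ref{p.6.3}, this converges to the characteristic function of a
non-degenerate Gaussian law. Proposition \ref{p.B.1} of Appendix \ref{s.B} now shows that
the four factors are of type $\mathrm{III}_1$.

For injectivity we use Pestov's theorem \cite[Theorem 1.1]{Pe}: the groups of $H^1$ paths
and loops in a compact Lie group, based or free, are amenable. That is, $\cG$ has a left
invariant mean on its bounded right uniformly continuous functions. For $y\in B(\cH)$, the
matrix coefficients of $h\mapsto U(h)yU(h)^*$ are such functions. Applying the mean to them
gives a projection of norm one from $B(\cH)$ onto $U(\cG)'$. Thus $U(\cG)'$ is injective.

A type $\mathrm{III}$ factor on a separable Hilbert space is anti-isomorphic to its
commutant. So $U(\cG)''$ is also an injective factor of type $\mathrm{III}_1$. By Connes
\cite{Co76} and Haagerup \cite{Ha}, there is only one such factor with separable predual.
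\end{proof}

\section{Application to pinned Wiener measure}\label{s.7}

\begin{proof}[Proof of Corollary \ref{c.1.9}]
We use the quasi-invariance theorem of \cite{MM} in the following form. For $k\in\cP_e$ and
$x\in G$, the image of $\mu^x$ under $g\mapsto gk$ is equivalent to $\mu^{xk(T)}$, and
similarly on the left. (Write $k=k_1k_2$ with $k_1=e$ on $[2T/3,T]$ and $k_2=e$ on
$[0,T/3]$. On $[0,2T/3]$ the bridge is equivalent to Brownian motion, so the claim for $k_1$
follows from the unpinned case and the Markov property. For $k_2$, reverse time.)

Choose a Borel map $x\mapsto s_x\in\cP_e$ with $s_x(T)=x$. The bijection
$(x,l)\mapsto ls_x$, where $l$ is a continuous based loop, carries $dx\otimes\mu^e$ to a
measure equivalent to $\mu$. Inserting the square root of the density gives a unitary
identification
\[
\cH=L^2(G)\otimes L^2(\mu^e).
\]
Under it $U(h)=1\otimes U_e(h)$ for $h\in\cL_e$. Hence $U_e(\cL_e)''\cong U(\cL_e)''$ and
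\begin{equation}\label{e.7.1}
\cQ=B(L^2(G))\,\bar\otimes\,U_e(\cL_e)' .
\end{equation}

In these coordinates, right translation by $k\in\cP_e$ is
\[
(x,l)\mapsto\big(xk(T),\ l\,s_x\,k\,s_{xk(T)}^{-1}\big),
\quad\text{with }s_x\,k\,s_{xk(T)}^{-1}\in\cL_e .
\]
So $R(k)$ is the product of a translation on $L^2(G)$ and a decomposable operator with
fibers in $R_e(\cL_e)$. The functions of $g(T)$ act on $L^2(G)$ only. By Theorem
\ref{t.1.4},
\[
\cQ\subset B(L^2(G))\,\bar\otimes\,R_e(\cL_e)'' .
\]
Comparison with Eq.~(\ref{e.7.1}) gives $U_e(\cL_e)'\subset R_e(\cL_e)''$. The reverse
inclusion holds because $U_e$ and $R_e$ commute.

If $G$ is semisimple, the classification follows from Theorem \ref{t.1.6}. The commutant of
the two-sided representation is $U_e(\cL_e)'\cap U_e(\cL_e)''$, which is then
$\mathbb C1$.
\end{proof}

\appendix

\section{The polar part of a symmetric operator}\label{s.A}

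\begin{lem}\label{l.A.1}
Let $D=V|D|$ be a closed, densely defined, symmetric operator whose polar part $V$ is
unitary. Put $K:=1-V^*$. For $\xi,\xi'\in\Dom D$,
\begin{equation}\label{e.A.1}
\|K\xi\|\le\|K(D-1)\xi\|\le2\|(D-1)\xi\|
\end{equation}
and
\begin{equation}\label{e.A.2}
|\langle K\xi,\xi'\rangle|\le\tfrac12\|(D-1)\xi\|\,\|K(D-1)\xi'\|
+\tfrac32\|K(D-1)\xi\|\,\|(D-1)\xi'\| .
\end{equation}
\end{lem}

\begin{proof}
Since $D\subset D^*=|D|V^*$, we have $V^*\xi\in\Dom|D|$ and $|D|V^*\xi=D\xi$. Also
$|D|\xi=V^*D\xi$. Therefore $|D|K\xi=-KD\xi$, that is,
\begin{equation}\label{e.A.3}
K\xi=-(|D|+1)^{-1}K(D-1)\xi .
\end{equation}
This proves Eq.~(\ref{e.A.1}).

As $K$ is normal, $\|K^*\xi'\|=\|K\xi'\|$. Hence
\[
\|(|D|-1)\xi'\|=\|(D-V)\xi'\|\le\|(D-1)\xi'\|+\|K\xi'\|\le3\|(D-1)\xi'\| .
\]
It follows that $(|D|+1)^{-1}\xi'=\frac12\xi'+r$ with $\|r\|\le\frac32\|(D-1)\xi'\|$. By
Eq.~(\ref{e.A.3}),
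\[
-\langle K\xi,\xi'\rangle=\tfrac12\langle(D-1)\xi,K^*\xi'\rangle
+\langle K(D-1)\xi,r\rangle .
\]
Applying Eq.~(\ref{e.A.1}) to $\xi'$ gives Eq.~(\ref{e.A.2}).
\end{proof}

\section{A criterion for type $\mathrm{III}_1$}\label{s.B}

We use the following theorem of Connes \cite[Section 3.2]{Co73}. Let $\cA$ be a factor with
a faithful normal state $\psi$. Then the invariant $S(\cA)$ is the intersection of the
spectra of the modular operators of $\psi|_{p\cA p}$, where $p$ runs over the non-zero
projections fixed by the modular group. Type $\mathrm{III}_1$ means $S(\cA)=[0,\infty)$. The
proposition below is a form of the standard central sequence method for computing this
invariant.

\begin{prop}\label{p.B.1}
Let $\cQ$ be a von Neumann algebra with a faithful normal state $\psi$ and modular group
$\sigma$. Let $z_n\in\cQ$ be unitaries with the following properties.
\begin{enumerate}
\item $[y,z_n]\to0$ strongly for all $y$ in a weakly dense unital $*$--subalgebra.
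\item $\psi(z_n^*\sigma_t(z_n))\to\hat\rho(t):=\int e^{it\lambda}\rho(d\lambda)$ for all
$t\in\mathbb R$, where $\rho$ is a probability measure with support $\mathbb R$.
\end{enumerate}
Then every $\sigma$--invariant subfactor $\cA\subset\cQ$ which contains all the $z_n$ is of
type $\mathrm{III}_1$.
\end{prop}

\begin{proof}
Strong convergence of bounded sequences does not depend on the choice of a faithful normal
representation. So we work in the GNS representation of $\psi$, with cyclic vector $\xi$ and
modular operator $\Delta_\psi$.

We first extend (1) to all $y\in\cQ$. For $r>0$ let
\[
z_{n,r}:=\sqrt{r/\pi}\int_{\mathbb R}e^{-rt^2}\sigma_t(z_n)\,dt,\quad\text{so that}\quad
z_{n,r}\xi=e^{-(\log\Delta_\psi)^2/4r}z_n\xi .
\]
By (2) and L\'evy's continuity theorem, the spectral measures of $\log\Delta_\psi$ in the
vectors $z_n\xi$ are tight. Hence $\delta_r:=\sup_n\|(z_n-z_{n,r})\xi\|\to0$ as
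$r\to\infty$. The element $z_{n,r}$ is entire for $\sigma$, and
$\|\sigma_{\pm i/2}(z_{n,r})\|\le e^{r/4}$. So $z_{n,r}\xi=z'\xi$ for some $z'\in\cQ'$ of
norm at most $e^{r/4}$. Consequently
\[
\|[y,z_n]\xi\|\le(1+e^{r/4})\|y\xi\|+\delta_r\|y\|\quad\text{for all }y\in\cQ .
\]
Together with (1) and Kaplansky's density theorem, this gives $[y,z_n]\xi\to0$ for every
$y\in\cQ$. Since $\xi$ is cyclic for $\cQ'$, we get $[y,z_n]\to0$ strongly. Applying
$\sigma_t$ shows that $[y,\sigma_t(z_n)]\to0$ strongly as well.

For $y\in\cQ$ and any vectors $\xi_1,\xi_2$, it follows that
\[
\langle[y,z_n^*\sigma_t(z_n)]\xi_1,\xi_2\rangle
=\langle\sigma_t(z_n)\xi_1,z_ny^*\xi_2\rangle
-\langle\sigma_t(z_n)y\xi_1,z_n\xi_2\rangle\longrightarrow0 .
\]
So every weak cluster point of $z_n^*\sigma_t(z_n)$ is central in $\cA$, and hence a scalar.
By (2) the scalar is $\hat\rho(t)$.

Let $p\in\cA$ be a non-zero projection fixed by $\sigma$. Then
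\[
\psi\big((pz_np)^*\sigma_t(pz_np)\big)=\psi\big(p\,z_n^*\sigma_t(z_n)\,p\big)+o(1)
\longrightarrow\psi(p)\hat\rho(t).
\]
The modular group of $\psi|_{p\cA p}$ is the restriction of $\sigma$. Let $\Delta_p$ be the
corresponding modular operator. The spectral measures of $\log\Delta_p$ in the vectors
$pz_np\,\xi$ therefore converge weakly to $\psi(p)\rho$. As $\rho$ has full support, the
spectrum of $\Delta_p$ is $[0,\infty)$. Connes' theorem gives $S(\cA)=[0,\infty)$.
\end{proof}

\end{document}
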